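\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\title{Isometric Embedding Theorem\\ in Real Algebraic Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove an algebraic form of Nash's isometric embedding theorem: every polynomial Riemannian metric on a smooth real affine variety with compact real locus is induced by a polynomial embedding into a Euclidean space, whose dimension depends only on that of the variety. Singular varieties are also allowed, with a bound in terms of the number of generators of the coordinate ring.

As applications, we embed regular metrics on compact nonsingular real algebraic sets by regular maps, and Nash metrics near arbitrary compact sets by Nash maps. We also show that compactness cannot be omitted.
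\end{abstract}

\noindent 2020 Mathematics Subject Classification: 53C42, 14P05, 14P20, 11E25

\noindent Keywords and Phrases: Isometric embedding, Real algebraic variety, Nash manifold, Sums of squares

\section{Introduction}
Every closed manifold has a real algebraic model, by Nash \cite{N1} and Tognoli \cite{T}. Nash also proved that every Riemannian metric $g$ on it can be written as
\begin{equation}\label{nash}
g=dF_1^2+\cdots+dF_N^2
\end{equation}
for an embedding $F$, where $N$ depends only on the dimension. He first found solutions of class $C^1$ (see \cite{N2}), then smooth solutions for smooth metrics (see \cite{N3}) and analytic solutions for analytic metrics (see \cite{N4}). We refer to \cite{G1} and \cite{G2} for the later development.

This paper asks whether (\ref{nash}) has an algebraic solution when $g$ is algebraic. This is a differential version of the problem of writing a positive polynomial as a sum of squares (compare the connection with Waring's problem in \cite[Section 2.1]{G2}). It is easy if the squares may be given signs, because
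\[2a\,db\,dc=d(ab)\,dc+d(ac)\,db-da\,d(bc).\]
For invariant metrics on compact homogeneous spaces, a solution is provided by the equivariant embeddings of Moore \cite{Mo}. For a general metric, however, the classical solutions are limits of infinite iterations and have no reason to be algebraic. As far as we know, the question was open even locally and even with no restriction on $N$.

We answer it affirmatively, with a uniform bound on $N$. Suppose $A$ is a finitely generated $\R$-algebra. Denote by $M(A)$ the space of its real points and set $Q(A)=\mathrm{Sym}^2_A\Omega_{A/\R}$. We call $g\in Q(A)$ \emph{positive} if it is positive definite on the Zariski tangent space at every point of $M(A)$. Our main result reads as follows (see Theorem \ref{main}):

\begin{theorem}\label{intro1}
For every $m\geq1$ there is an integer $N(m)$ with the following property. If $A$ is generated by $m$ elements, $M(A)$ is compact and $g\in Q(A)$ is positive, then there are generators $F_1,\ldots,F_{N(m)}$ of the algebra $A$ such that
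\[g=dF_1^2+\cdots+dF_{N(m)}^2\quad\text{in }Q(A).\]
If $A$ is smooth of dimension $n$, then $N(2n+1)$ functions suffice.
\end{theorem}

For example, a metric on the $n$-torus whose coefficients are trigonometric polynomials is induced by an embedding whose components are trigonometric polynomials, and their number is independent of the metric. The theorem also answers the question for the two larger classes of algebraic functions (see Theorem \ref{regular} and Theorem \ref{nashcase}):

\begin{theorem}
\begin{enumerate}
\item A regular Riemannian metric on a compact nonsingular real algebraic set of dimension $n$ is induced by a biregular embedding into $\R^{N(2n+1)}$.
\item Suppose $M$ is an $n$-dimensional Nash manifold with a Nash Riemannian metric. Every compact subset of $M$ has a neighborhood admitting an isometric Nash embedding into $\R^{N(2n+2)}$. In particular, $M$ itself admits one if it is compact.
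\end{enumerate}
\end{theorem}

The hyperbolic plane shows that (2) cannot be made global (see Proposition \ref{noncompact}). We also obtain an approximation theorem for short maps (see Corollary \ref{density}). Our constant $N(m)$ is far larger than the bounds known for smooth embeddings, and we do not determine its best value.

The proof has three steps. First, a polynomial approximation of a $C^1$ solution leaves an error of the form $\sum a^2d\ell^2$ with linear functions $\ell$. Second, we absorb each $a^2d\ell^2$ by a rapidly oscillating map, following the idea of Nash's twist in \cite{N2}. We construct a polynomial twist of frequency $k$ whose error is exactly $k^{-2}$ times a form independent of $k$. Third, since this error stays in one finite-dimensional vector space as $k\to\infty$, the ordinary implicit function theorem removes it without leaving the polynomials.

\textbf{Organization of this article.} Section \ref{lin} provides the finite-dimensional submersions needed for the third step; the point is that the number of components does not grow with the degree. In Section \ref{sos} we use them to bound the number of squares representing a positive function. Section \ref{twist} contains the polynomial twist. The embedding theorem and its applications are proved in Section \ref{emb}.

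\textbf{Conventions.} Algebras are commutative, and real points carry the Euclidean topology. We follow \cite{BCR} for real algebraic sets, regular functions and Nash manifolds; thus a Nash function is analytic and semialgebraic, and a Nash manifold is a semialgebraic analytic submanifold of a Euclidean space. A metric is regular (resp. Nash) if it can be written as $\sum G_{ij}dx_idx_j$ with regular (resp. Nash) functions $G_{ij}$, where the $x_i$ are the ambient coordinates. For tuples $a=(a_i)$ and $b=(b_j)$ we write
\[|a|^2=\sum a_i^2,\qquad |da|^2=\sum da_i^2,\qquad a\otimes b=(a_ib_j)_{i,j},\]
and we extend tuples by zeros when necessary. For $m\geq 1$ we set
\[R=R_m=\R[x_1,\ldots,x_{m+1}]/(|x|^2-1),\qquad g_0=|dx|^2.\]
Since $R$ is a smooth domain, identities in $R$ and in $Q(R)$ can be checked on any nonempty open subset of $M(R)=S^m$.

\section{Two Linearizations on the Sphere}\label{lin}
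Fix $m\geq1$ and put $s=m+2$, $D_0=s(2s+1)$ and $c_0=s(3s+3)^{s-1}$. For $D\geq0$, define
\[\Delta_D=\{\xi\in\mathbb{Z}_{\geq0}^s:\xi_1+\cdots+\xi_s=D\},\]
and for $\zeta\in\Delta_{2D}$ define $P_\zeta=\{\xi\in\Delta_D:\zeta-\xi\in\Delta_D\}$.

\begin{proposition}\label{grid}
Suppose $D\geq D_0$. There is a subset $\Xi\subseteq\Delta_D$ with at most $c_0$ elements such that for every $\zeta\in\Delta_{2D}$:
\begin{enumerate}
\item The set $P_\zeta\cap\Xi$ is nonempty.
\item A real polynomial of degree at most two vanishing on $P_\zeta\cap\Xi$ vanishes on $P_\zeta$.
\end{enumerate}
\end{proposition}
\begin{proof}
Set $L=\lfloor D/s\rfloor-1$. Then $L\geq2s$ and
\[s(L+1)\leq D<s(L+2)\leq(s+1)L.\]
Let $\Xi$ consist of those $\xi\in\Delta_D$ whose coordinates, with at most one exception, are congruent to $0$, $1$ or $2$ modulo $L$. At most $3(s+1)$ integers in $[0,D]$ satisfy this congruence, so $\#\Xi\leq c_0$.

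Let $\zeta\in\Delta_{2D}$. By symmetry we may assume that $\zeta_s$ is its largest coordinate, so $\zeta_s\geq2D/s\geq2L+2$. For $i<s$ put
\[r_i=\min\{2,\zeta_i\},\qquad n_i=\lfloor(\zeta_i-r_i)/L\rfloor.\]
We have $Ln_i\geq\zeta_i-L-1$, hence
\[L\sum_{i<s}n_i\geq2D-\zeta_s-(s-1)(L+1)\geq D-\zeta_s.\]
Let $n$ be the least nonnegative integer with $Ln\geq D-\zeta_s$. By the last inequality we can write $n=\sum_{i<s}k_i$ with $0\leq k_i\leq n_i$. Moreover,
\[Ln\leq\max\{0,D-\zeta_s+L\}\leq D-L\leq D-2s.\]

Consider the grid of all $\xi$ with
\[\xi_i\in Lk_i+\{0,\ldots,r_i\}\quad(i<s),\qquad\xi_s=D-\sum_{i<s}\xi_i.\]
Its points satisfy $0\leq\xi_i\leq\zeta_i$ for $i<s$, and
\[0\leq D-Ln-2(s-1)\leq\xi_s\leq D-Ln\leq\zeta_s.\]
So the grid is contained in $P_\zeta\cap\Xi$, which proves (1).

For (2), eliminate $\xi_s$ from the given polynomial. The result has degree at most two in each of $\xi_1,\ldots,\xi_{s-1}$. If $\zeta_i\geq2$, the coordinate $\xi_i$ takes three values on the grid. If $\zeta_i\leq1$, then $k_i=0$ and it takes all values in $\{0,\ldots,\zeta_i\}$. Treating one variable at a time, we see that the polynomial vanishes on $\prod_{i<s}\{0,\ldots,\zeta_i\}$, hence on $P_\zeta$.
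\end{proof}

\begin{definition}
Let $V_D\subseteq R$ be the image of the polynomials of degree at most $D$. Let $W_D\subseteq Q(R)$ be the real span of the forms $dp\,dq$ with $p,q\in V_D$.
\end{definition}

Both spaces are finite-dimensional. For $\xi\in\Delta_D$ we write $x^\xi=x_1^{\xi_1}\cdots x_{m+1}^{\xi_{m+1}}$, the last coordinate $\xi_s$ being unused. These monomials span $V_D$.

\begin{proposition}\label{onto}
Suppose $D\geq D_0$ and $\Xi$ is as in Proposition \ref{grid}. We have
\[V_{2D}=\sum_{\xi\in\Xi}x^\xi\,V_D,\qquad W_D=\sum_{\xi\in\Xi}d(x^\xi)\,dV_D.\]
\end{proposition}
\begin{proof}
The first equation follows from Proposition \ref{grid}, (1). The space $W_D$ is spanned by the forms $d(x^\xi)\,d(x^{\zeta-\xi})$ with $\zeta\in\Delta_{2D}$ and $\xi\in P_\zeta$. Fix $\zeta$. On the open subset $x_1\cdots x_{m+1}\neq0$ of the sphere, such a form is equal to
\[\Theta(\xi)=x^\zeta\Big(\sum_{i\leq m+1}\xi_i\frac{dx_i}{x_i}\Big)\Big(\sum_{i\leq m+1}(\zeta_i-\xi_i)\frac{dx_i}{x_i}\Big).\]
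Here $\Theta$ is a polynomial map of degree at most two from $\R^s$ to a finite-dimensional real vector space. By Proposition \ref{grid}, (2), a linear functional vanishing on $\Theta(P_\zeta\cap\Xi)$ vanishes on $\Theta(P_\zeta)$. So these two sets have the same span, which gives the second equation.
\end{proof}

\begin{corollary}\label{open}
Suppose $D\geq D_0$ and set $c_1=c_0(1+2m(m+1))$.
\begin{enumerate}
\item Every element of $V_{2D}$ sufficiently close to $1$ is equal to $|a|^2$ for some $a\in V_D^{\oplus c_1}$.
\item For every $\beta\in R$ and all sufficiently large constants $C$, the element $C-\beta$ is a sum of $c_1$ squares in $R$.
\item There is an $f\in V_D^{\oplus c_0}$ at which the map
\[V_D^{\oplus c_0}\longrightarrow W_D,\qquad f'\longmapsto|df'|^2\]
is a submersion.
\end{enumerate}
\end{corollary}
\begin{proof}
\begin{enumerate}
\item For $\xi\in\Delta_D$ we have the telescoping sum
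\[1-(x^\xi)^2=\sum_{i=1}^{m+1}\Big(\prod_{j<i}x_j^{2\xi_j}\Big)\Big(\sum_{l\neq i}x_l^2\Big)\Big(\sum_{0\leq r<\xi_i}x_i^{2r}\Big).\]
If $\xi_i>0$, the last factor is a positive polynomial in one variable, hence a sum of two squares of polynomials of degree at most $\xi_i-1$. So $1-(x^\xi)^2$ is a sum of $2m(m+1)$ squares of elements of $V_D$. Averaging over $\xi\in\Xi$, we obtain an $e\in V_D^{\oplus c_1}$ with $|e|^2=1$ which has a nonzero multiple of each $x^\xi$, $\xi\in\Xi$, among its components. By Proposition \ref{onto}, the map $V_D^{\oplus c_1}\to V_{2D}$, $a\mapsto|a|^2$, is a submersion at $e$. Hence its image contains a neighborhood of $1$.
\item Choose $D\geq D_0$ with $\beta\in V_{2D}$ and apply (1) to $1-\beta/C$.
\item Take $f=(x^\xi)_{\xi\in\Xi}$. The derivative at $f$ is $w\mapsto2\sum d(x^\xi)\,dw_\xi$, which is surjective by Proposition \ref{onto}.\qedhere
\end{enumerate}
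\end{proof}

\section{Sums of Squares of Bounded Length}\label{sos}
If $M(A)$ is compact, every element of $A$ which is strictly positive on $M(A)$ is a sum of squares, by a theorem of Schm\"udgen \cite{Sch}. We need to control the number of squares. To do so, we follow the algebraic proof of that theorem due to W\"ormann (see \cite{BW}), using Corollary \ref{open} in place of an induction on degrees.

The first ingredient is a bound on the level, which is due to Mah\'e \cite{Ma}. We recall its proof.

\begin{proposition}\label{level}
Suppose $B$ is a finitely generated $\R$-algebra of dimension at most $d$ without real points. Then $-1$ is a sum of $2^{d+1}+d$ squares in $B$.
\end{proposition}
\begin{proof}
We use induction on $d$, the case $d=-1$ being that of the zero ring. If $\nu$ is nilpotent, $1+\nu$ is the square of a unit. So we may assume that $B$ is reduced. Its total ring of fractions is a product of fields of transcendence degree at most $d$ over $\R$. None of them is formally real, by the Artin--Lang theorem (see \cite[Theorem 4.1.2]{BCR}). In such a field, $-1$ is a sum of $2^d$ squares by a theorem of Pfister \cite{P}. Clearing denominators gives
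\[-q^2=a_1^2+\cdots+a_{2^d}^2\]
for a nonzerodivisor $q\in B$. The induction hypothesis for $B/(q^2)$ gives $-1=\sum b_j^2+q^2c$ with $2^d+d-1$ elements $b_j$. Write $c=u^2-v^2$. Then $q^2c=(qu)^2+\sum(va_i)^2$ is a sum of $2^d+1$ squares, and the statement follows.
\end{proof}

In the rest of this section, a \emph{bounded sum} means a sum of squares whose number of terms is bounded by a function of $m$ alone. This property is preserved under positive scalar multiples, and under adding or multiplying two such sums.

\begin{corollary}\label{fraction}
Suppose $A$ is a finitely generated $\R$-algebra of dimension at most $m$ and $\alpha\in A$ is strictly positive on $M(A)$. There are bounded sums $\sigma,\tau\in A$ with $\sigma\alpha=1+\tau$.
\end{corollary}
\begin{proof}
The algebra $A[y]/(y^2+\alpha)$ is free over $A$ with basis $1,y$ and has no real points. Write $-1=\sum(a_i+b_iy)^2$ by Proposition \ref{level}. Comparing the coefficients of $1$, we get $\alpha\sum b_i^2=1+\sum a_i^2$.
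\end{proof}

\begin{proposition}\label{positive}
There is a constant $c_2=c_2(m)$ such that every $\alpha\in R_m$ which is strictly positive on $S^m$ is a sum of $c_2$ squares in $R_m$.
\end{proposition}
\begin{proof}
Take $\sigma,\tau$ as in Corollary \ref{fraction}. By Corollary \ref{open}, (2), there is a $C>0$ such that $C-\sigma$ and $C+\alpha$ are bounded sums. Set $v=1-\sigma/C$, so that $v$ and $1-v$ are bounded sums.

A polynomial $\psi(X)$ which is nonnegative on $[0,1]$ has the form $\psi_0^2+X(1-X)\psi_1^2$, by the Markov--Luk\'acs theorem (see \cite[Part Six, Problems 46 and 47]{PS}). Hence $\psi(v)$ is a bounded sum, whatever the degree of $\psi$.

Choose an even integer $k\geq C^2$ and set $h(X)=1+X+\cdots+X^{k-1}$. Multiplying the identity $1=v^k+(1-v)h(v)$ by $\alpha$, we obtain
\[\alpha=(C+\alpha)v^k+\frac{\tau\,h(v)}{C}+\Big(\frac{h(v)}{C}-Cv^k\Big).\]
Since $h(X)\geq kX^k\geq C^2X^k$ on $[0,1]$, all three terms are bounded sums.
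\end{proof}

\begin{proposition}\label{quotient}
For every $m\geq1$ there is an $m'$ such that every $\R$-algebra $A$ with $m$ generators and with $M(A)$ compact is a quotient of $R_{m'}$.
\end{proposition}
\begin{proof}
Scale the generators $z=(z_1,\ldots,z_m)$ so that $\rho=1-|z|^2$ is strictly positive on $M(A)$. Corollary \ref{fraction} gives bounded sums $\sigma,\tau$ with $\sigma\rho=1+\tau$. Call this element $u$. Both $u$ and $u\rho=\sigma\rho^2$ are bounded sums.

The algebra $A[y]/(y^2-\rho)$ is a quotient of $R_m$. By Corollary \ref{open}, (2), we have $C-u=\sum_{i\leq c_1}(a_i+b_iy)^2$ in it for some $C>0$. So
\[C-u=|a|^2+\rho|b|^2\]
in $A$, which shows that $u(C-u)$ is a bounded sum. The identities
\[C(C-u)=(C-u)^2+u(C-u),\qquad C-|z|^2=(C-u)+u\rho+\tau|z|^2\]
now show in turn that $C-u$ and $C-|z|^2$ are bounded sums. Write $C-|z|^2=|w|^2$. The components of $(z,w)/\sqrt C$ generate $A$, their squares add up to $1$, and their number is bounded in terms of $m$.
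\end{proof}

\section{A Polynomial Twist}\label{twist}
If $a,e$ are tuples of functions and $|e|^2=1$, then $\sum e_ide_i=0$ and therefore
\begin{equation}\label{tensor}
|d(a\otimes e)|^2=|da|^2+|a|^2|de|^2.
\end{equation}
Nash's twist is based on the choice $e=(\cos k\ell,\sin k\ell)$, which is transcendental. We replace it by a map built from Chebyshev polynomials. These also underlie the familiar polynomial self-maps of spheres (compare \cite{W}); the tensor square below serves to make the induced metric exactly computable in low degree.

\begin{proposition}\label{cheb}
Suppose $\ell$ is a linear form of norm one on $\R^{m+1}$ and $k\geq1$. There is an $E_{\ell,k}\in R^{\oplus(m^2+m+2)}$ such that
\[|E_{\ell,k}|^2=1,\qquad|dE_{\ell,k}|^2=g_0+k^2d\ell^2.\]
\end{proposition}
\begin{proof}
After an orthogonal change of coordinates, we may write $x=(\ell,b)$, where $b$ has $m$ components. Let $T_k$ and $U_{k-1}$ be the polynomials with $T_k(\cos\theta)=\cos k\theta$ and $U_{k-1}(\cos\theta)\sin\theta=\sin k\theta$. Define
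\[E_{\ell,k}=\Big(\ell,\ T_k(\ell)\,b,\ \tfrac1{\sqrt2}U_{k-1}(\ell)\,b\otimes b,\ \tfrac1{\sqrt2}U_{k-1}(\ell)\,|b|^2\Big).\]
On the open subset $b\neq0$, write $\ell=\cos\theta$ and $b=w\sin\theta$ with $0<\theta<\pi$ and $|w|=1$. Set $w'=\frac1{\sqrt2}(w\otimes w,1)$. Then $|w'|=1$, and $|dw'|^2=|dw|^2$ by (\ref{tensor}). We have
\[E_{\ell,k}=(\cos\theta,\ z\sin\theta),\qquad z=(w\cos k\theta,\ w'\sin k\theta).\]
Hence $|z|=1$ and $|E_{\ell,k}|=1$. Applying (\ref{tensor}) twice more, we get $|dz|^2=k^2d\theta^2+|dw|^2$ and
\[|dE_{\ell,k}|^2=d\theta^2+\sin^2\theta\,|dw|^2+k^2\sin^2\theta\,d\theta^2=g_0+k^2d\ell^2.\qedhere\]
\end{proof}

\begin{corollary}\label{error}
For every tuple $a$ of elements of $R$, we have
\[\big|d\big(k^{-1}a\otimes E_{\ell,k}\big)\big|^2=|a|^2d\ell^2+k^{-2}|d(a\otimes x)|^2.\]
\end{corollary}
\begin{proof}
By (\ref{tensor}), both sides are equal to $|a|^2d\ell^2+k^{-2}(|da|^2+|a|^2g_0)$.
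\end{proof}

\section{The Isometric Embedding Theorem}\label{emb}
Recall Nash's $C^1$ theorem \cite{N2}: if $(M,g)$ is a closed Riemannian $m$-manifold and $\phi:M\to\R^{m+2}$ is a smooth embedding such that $g-|d\phi|^2$ is positive definite, then $\phi$ is a uniform limit of isometric embeddings of class $C^1$. We will not use the smooth or analytic embedding theorems.

Let $\ell_1,\ldots,\ell_J$, where $J=\binom{m+2}{2}$, be the linear forms $x_i$ and $(x_i+x_l)/\sqrt2$, $i<l$. Their squares form a basis of the space of quadratic forms on $\R^{m+1}$. Hence for every symmetric matrix $H$ over $R$ we have
\begin{equation}\label{basis}
\sum_{i,l}H_{il}\,dx_idx_l=\sum_j\lambda_j(H)\,d\ell_j^2,
\end{equation}
where $\lambda_j(H)$ is a fixed real linear combination of the entries of $H$.

\begin{proposition}\label{approx}
Suppose $g\in Q(R)$ is positive and $\varepsilon>0$. There are $p\in R^{\oplus(m+2)}$ and $\alpha_1,\ldots,\alpha_J\in R$ such that $|p|<\varepsilon$ and $\alpha_j>0$ on $S^m$, and
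\[g=|dp|^2+\sum_j\alpha_j\,d\ell_j^2.\]
\end{proposition}
\begin{proof}
Choose $\delta>0$ such that $g'=g-\delta\sum d\ell_j^2$ is positive. Applying Nash's $C^1$ theorem to a small multiple of the standard embedding, we find a $C^1$ map $\phi:S^m\to\R^{m+2}$ with $|d\phi|^2=g'$ and $|\phi|<\varepsilon$. Approximate $\phi$ in the $C^1$ topology by a polynomial map $p$. Then $|p|<\varepsilon$, and the form $h=g'-|dp|^2\in Q(R)$ can be made uniformly as small as we wish on unit tangent vectors.

Represent $h$ by a symmetric matrix $G$ over $R$. Let $\Pi=I-xx^{t}$ be the orthogonal projection to the tangent space. Since $\Pi\,dx=dx$, the matrix $H=\Pi G\Pi$ also represents $h$. Its entries are the values of the bilinear form of $h$ on the projections of the standard basis vectors. So they are uniformly small, and we may assume $|\lambda_j(H)|<\delta$ on $S^m$. Now take $\alpha_j=\delta+\lambda_j(H)$ and use (\ref{basis}).
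\end{proof}

\begin{theorem}\label{sphere}
There is a constant $c_3=c_3(m)$ such that for every positive $g\in Q(R_m)$ and every $\varepsilon>0$, there is an $F\in R_m^{\oplus c_3}$ with $g=|dF|^2$ and $|F|<\varepsilon$ on $S^m$.
\end{theorem}
\begin{proof}
Take $p$ and $\alpha_j$ as in Proposition \ref{approx}, with $|p|<\varepsilon$. We choose a degree $D$, a small number $t$ and a frequency $k$, in this order.
\begin{enumerate}
\item\emph{The choice of $D$.} Let $\delta>0$ be smaller than the minimum of every $\alpha_j$ on $S^m$. By Proposition \ref{positive}, we have $\alpha_j-\delta=|b_j|^2$ with $b_j\in R^{\oplus c_2}$. Choose $D>D_0$ such that the components of all $b_j$ lie in $V_{D-1}$. Let $f\in V_D^{\oplus c_0}$ be given by Corollary \ref{open}, (3). Differentiating polynomial representatives of $f$ of degree at most $D$ and using (\ref{basis}), we obtain
\[|df|^2=\sum_j\beta_j\,d\ell_j^2,\qquad\beta_j\in V_{2D-2}.\]
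\item\emph{The choice of $t$.} Apply Corollary \ref{open}, (1) in degree $D-1$. For all sufficiently small $t>0$ it gives
\[\delta-t^2\beta_j=|b_j'|^2,\qquad b_j'\in V_{D-1}^{\oplus c_1}.\]
Fix such a $t$ which also satisfies $|p|^2+t^2|f|^2<\varepsilon^2$ on $S^m$. The tuples $a_j=(b_j,b_j')$ have $c_1+c_2$ components in $V_{D-1}$ and satisfy $|a_j|^2=\alpha_j-t^2\beta_j$. Therefore
\begin{equation}\label{reserve}
g=|dp|^2+t^2|df|^2+\sum_j|a_j|^2d\ell_j^2.
\end{equation}
\item\emph{The choice of $k$.} Set $G_{j,k}=k^{-1}a_j\otimes E_{\ell_j,k}$. Corollary \ref{error} gives
\begin{equation}\label{twisted}
\sum_j|dG_{j,k}|^2=\sum_j|a_j|^2d\ell_j^2+k^{-2}r,\qquad r=\sum_j|d(a_j\otimes x)|^2.
\end{equation}
The form $r$ does not depend on $k$. It belongs to $W_D$, because the components of $a_j\otimes x$ lie in $V_D$. By Corollary \ref{open}, (3), for all large $k$ there are $f_k\in V_D^{\oplus c_0}$ with $f_k\to f$ and
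\begin{equation}\label{corrected}
|df_k|^2=|df|^2-t^{-2}k^{-2}r.
\end{equation}
\end{enumerate}
Define $F=(p,\ tf_k,\ G_{1,k},\ldots,G_{J,k})$. The equations (\ref{reserve}), (\ref{twisted}) and (\ref{corrected}) give $|dF|^2=g$. Moreover,
\[|F|^2=|p|^2+t^2|f_k|^2+k^{-2}\sum_j|a_j|^2<\varepsilon^2\]
on $S^m$ if $k$ is large. Finally, the number of components of $F$ is
\[c_3=m+2+c_0+J(c_1+c_2)(m^2+m+2),\]
which depends only on $m$.
\end{proof}

We can now treat an arbitrary algebra with compact real locus.

\begin{theorem}\label{main}
For every $m\geq1$ there is an integer $N(m)$ with the following property. Suppose $A$ is an $\R$-algebra with $m$ generators, $M(A)$ is compact, $g\in Q(A)$ is positive and $\varepsilon>0$. Then there is an $F\in A^{\oplus N(m)}$ such that:
\begin{enumerate}
\item We have $g=|dF|^2$ in $Q(A)$.
\item The components of $F$ generate $A$.
\item We have $|F|<\varepsilon$ on $M(A)$.
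\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{quotient}, we may write $A=R_{m'}/(q_1,\ldots,q_r)$, where $m'$ depends only on $m$. Lift $g$ to $\tilde g\in Q(R_{m'})$ and set
\[h=\sum_i\big(q_i^2\,g_0+dq_i^2\big).\]
The form $h$ maps to zero in $Q(A)$. It is a nonnegative function on the compact space of unit tangent vectors of $S^{m'}$. Its zeros are exactly the unit Zariski tangent vectors of $\mathrm{Spec}\,A$ at real points, and $\tilde g$ is strictly positive on them. By compactness, $\tilde g+Ch$ is positive for large $C$. So we may assume that $\tilde g$ itself is positive.

Choose $0<t<\varepsilon/2$ such that $\tilde g-t^2g_0$ is positive. Theorem \ref{sphere} gives $\tilde g-t^2g_0=|dF'|^2$ with $|F'|<\varepsilon/2$ on the sphere. The image of $(tx,F')$ in $A$ has the three required properties. Thus we can take $N(m)=m'+1+c_3(m')$.
\end{proof}

A smooth affine scheme of dimension $n$ over an infinite field has a closed embedding into affine $(2n+1)$-space, by generic projection (see \cite{Sr}). This gives the last statement of Theorem \ref{intro1}.

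\begin{corollary}\label{density}
Suppose $A$ is smooth of dimension $n$, $M=M(A)$ is compact and $g\in Q(A)$ is positive. Let $u:M\to\R^l$ be a $C^1$ map with $|du|^2\leq g$. Then
\[(u,0):M\longrightarrow\R^{l+N(2n+1)}\]
is a uniform limit of isometric embeddings with components in $A$. If $u$ is isometric, it is a limit of such embeddings in the $C^1$ topology.
\end{corollary}
\begin{proof}
For $0<t<1$, approximate $(1-t)u$ in the $C^1$ topology by $p\in A^{\oplus l}$, so closely that $g-|dp|^2$ is positive. Theorem \ref{main} gives $g-|dp|^2=|dF|^2$ with $F$ a uniformly small embedding. Then $(p,F)$ is an isometric embedding, and it tends uniformly to $(u,0)$ as $t$ and the two errors tend to zero. If $u$ is isometric, $|dF|^2=|du|^2-|dp|^2$ tends uniformly to zero as well.
\end{proof}

To pass to regular and Nash metrics, we choose a suitable coordinate ring.

\begin{proposition}\label{model}
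Suppose $Y$ is a nonsingular real algebraic set of dimension $n$. Any finite set of regular functions on $Y$ is contained in a smooth algebra $A$ of regular functions which contains the polynomial functions, satisfies $M(A)=Y$ and is generated by $2n+1$ elements.
\end{proposition}
\begin{proof}
Let $P$ be the algebra of polynomial functions on $Y$. The singular locus of $\mathrm{Spec}\,P$ has no real points. So the sum of the squares of a set of generators of its ideal has no zero on $Y$. Let $q$ be the product of this sum with denominators of the given functions, chosen without zeros on $Y$. Then $A=P[1/q]$ is smooth of dimension $n$ and $M(A)=Y$. The bound on the number of generators was recalled above.
\end{proof}

\begin{theorem}\label{regular}
A regular Riemannian metric on a compact nonsingular real algebraic set $Y$ of dimension $n$ is induced by a biregular isomorphism from $Y$ to an algebraic subset of $\R^{N(2n+1)}$.
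\end{theorem}
\begin{proof}
Apply Proposition \ref{model} to the coefficients of the metric, and then apply Theorem \ref{main}. The resulting map is a closed embedding of $\mathrm{Spec}\,A$. Hence the image of $Y$ is algebraic and the inverse map is polynomial.
\end{proof}

The next proof makes use of singular algebras in Theorem \ref{main}.

\begin{theorem}\label{nashcase}
Suppose $M$ is a Nash manifold of dimension $n$, $g$ is a Nash Riemannian metric on $M$ and $K\subseteq M$ is compact. There are an open semialgebraic neighborhood $U$ of $K$ and an isometric Nash embedding $U\to\R^{N(2n+2)}$ with bounded image.
\end{theorem}
\begin{proof}
There are finitely many connected components, and bounded images can be translated apart. So we may assume that $M$ is connected. Write $g=\sum G_{ij}dx_idx_j$. By the Artin--Mazur theorem (see \cite[Theorem 8.4.4]{BCR}), a Nash diffeomorphism identifies $M$ with an open semialgebraic subset of a nonsingular algebraic set $Y$, in such a way that the $x_i$ and the $G_{ij}$ become polynomial functions on $Y$. Take $A$ as in Proposition \ref{model}. Then $g$ comes from an element of $Q(A)$, and generators $z=(z_1,\ldots,z_{2n+1})$ of $A$ identify $Y$ with a closed subset of $\R^{2n+1}$.

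Choose $\rho$ such that $|z|<\rho$ on $K$. By the Weierstrass theorem, there is a polynomial $\chi_0(z)$ which is greater than $1$ on $K$ and negative on the compact set $(Y\setminus M)\cap\{|z|\leq2\rho\}$. For large $k$, the polynomial
\[\chi=\chi_0-(|z|^2/\rho^2)^k\]
is positive on $K$, and negative both on $Y\setminus M$ and where $|z|\geq2\rho$. Hence $K'=\{\chi\geq0\}\cap Y$ is a compact subset of $M$, and $U=\{\chi>0\}\cap Y$ contains $K$.

The algebra $A'=A[y]/(y^2-\chi^3)$ has $2n+2$ generators. Its real locus lies over $K'$ and is compact. For $t>0$, consider
\[g'=g-\tfrac94\,t\,\chi\,d\chi^2+t\,dy^2\in Q(A').\]
If $t$ is small, $g-\frac94t\chi\,d\chi^2$ is positive definite on $T_wY$ for all $w\in K'$. The Zariski tangent space of $A'$ at a real point over $w$ is a subspace of $T_wY\oplus\R$, so $g'$ is positive. Theorem \ref{main} gives generators $F$ of $A'$ with $g'=|dF|^2$.

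The Nash map $\iota:U\to M(A')$, $w\mapsto(w,\chi(w)^{3/2})$, is a homeomorphism onto its image. It satisfies $\iota^*(dy^2)=\frac94\chi\,d\chi^2$, hence $\iota^*g'=g$. So $F\circ\iota$ is the required embedding.
\end{proof}

\begin{remark}
Taking $K$ to be a point, we see that every germ of an $n$-dimensional Riemannian metric with algebraic analytic coefficients is induced by $N(2n+2)$ algebraic analytic functions.
\end{remark}

In contrast with the smooth theory, none of the three embedding theorems extends to noncompact manifolds, even if the dimension of the target is unrestricted.

\begin{proposition}\label{noncompact}
\begin{enumerate}
\item The line with the regular metric $dy^2/(1+y^2)$ and the upper half-plane with the metric $(dx^2+dy^2)/y^2$ have no isometric Nash immersion into any Euclidean space.
\item There is a polynomial Riemannian metric on $\R^2$ which is not induced by any polynomial map to a Euclidean space.
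\end{enumerate}
\end{proposition}
\begin{proof}
\begin{enumerate}
\item In the second case, restrict to $x=0$. In both cases an immersion would give Nash functions $F_i(y)$ with $\sum F_i'(y)^2\sim y^{-2}$ as $y\to+\infty$. By its Puiseux expansion, each nonconstant $F_i$ satisfies $F_i'(y)\sim a_iy^{q_i-1}$ with $a_i\neq0$ and $q_i\neq0$. So $\sum F_i'(y)^2$ is asymptotic to a positive multiple of $y^{2q-2}$, where $q=\max q_i\neq0$. This is a contradiction.
\item The polynomial $P=x^4y^2+x^2y^4-3x^2y^2+2$, a shift of Motzkin's polynomial, is at least $1$ by the inequality of arithmetic and geometric means. It is not a sum of squares of polynomials. Indeed, by its Newton polygon, these polynomials could involve only $1$, $xy$, $x^2y$ and $xy^2$, which would make the coefficient of $x^2y^2$ nonnegative. But $P\,dx^2+dy^2=|dF|^2$ would imply $P=\sum(\partial F_i/\partial x)^2$.\qedhere
\end{enumerate}
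\end{proof}

\begin{thebibliography}{BCR}
\bibitem[BW]{BW} R. Berr and T. W\"ormann, \emph{Positive polynomials on compact sets}, Manuscripta Math. 104 (2001), 135--143.
\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Ergeb. Math. Grenzgeb. (3) 36, Springer, 1998.
\bibitem[G1]{G1} M. Gromov, \emph{Partial Differential Relations}, Ergeb. Math. Grenzgeb. (3) 9, Springer, 1986.
\bibitem[G2]{G2} M. Gromov, \emph{Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems}, Bull. Amer. Math. Soc. 54 (2017), 173--245.
\bibitem[Ma]{Ma} L. Mah\'e, \emph{Level and Pythagoras number of some geometric rings}, Math. Z. 204 (1990), 615--629.
\bibitem[Mo]{Mo} J. D. Moore, \emph{Equivariant embeddings of Riemannian homogeneous spaces}, Indiana Univ. Math. J. 25 (1976), 271--279.
\bibitem[N1]{N1} J. Nash, \emph{Real algebraic manifolds}, Ann. of Math. 56 (1952), 405--421.
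\bibitem[N2]{N2} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.
\bibitem[N3]{N3} J. Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. 63 (1956), 20--63.
\bibitem[N4]{N4} J. Nash, \emph{Analyticity of the solutions of implicit function problems with analytic data}, Ann. of Math. 84 (1966), 345--355.
\bibitem[P]{P} A. Pfister, \emph{Zur Darstellung definiter Funktionen als Summe von Quadraten}, Invent. Math. 4 (1967), 229--237.
\bibitem[PS]{PS} G. P\'olya and G. Szeg\H{o}, \emph{Problems and Theorems in Analysis II}, Springer, 1976.
\bibitem[Sch]{Sch} K. Schm\"udgen, \emph{The $K$-moment problem for compact semi-algebraic sets}, Math. Ann. 289 (1991), 203--206.
\bibitem[Sr]{Sr} V. Srinivas, \emph{On the embedding dimension of an affine variety}, Math. Ann. 289 (1991), 125--132.
\bibitem[T]{T} A. Tognoli, \emph{Su una congettura di Nash}, Ann. Scuola Norm. Sup. Pisa 27 (1973), 167--185.
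\bibitem[W]{W} R. Wood, \emph{Polynomial maps from spheres to spheres}, Invent. Math. 5 (1968), 163--168.
\end{thebibliography}
\end{document}
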